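\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\Qb{\overline{\mathbb Q}}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\sE{\mathsf E}
\def\sZ{\mathsf Z}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Counting points in polynomial time]{Branched covers, zeta functions, and Gaussian hypergeometric functions in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the zeta function of a variety over $\F_q$, defined by equations of bounded degree in a bounded number of variables, can be computed deterministically in time polynomial in $\log q$. This extends the theorems of Schoof and Pila to every dimension. As an application, we evaluate Gaussian hypergeometric functions of fixed rank, with characters of fixed order, in polynomial time.
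\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $q$ be an odd prime power and $\chi$ the quadratic character of $\F_q$. For $\lambda\in\F_q$, consider the sum
\begin{equation}\label{eq:intro}
\sum_{x_1,\dots,x_n\in\F_q}\chi\bigl(x_1\cdots x_n(1-x_1)\cdots(1-x_n)(1-\lambda x_1\cdots x_n)\bigr).
\end{equation}
When $n=1$ and $\lambda\ne0,1$, it counts the points of an elliptic curve, and the algorithm of Schoof \cite{Schoof} evaluates it in $(\log q)^{O(1)}$ bit operations. Pila \cite{Pila} extended that algorithm to curves of fixed genus and abelian varieties of fixed dimension; see also \cite{AH}. Both find the action of Frobenius on $\ell$-torsion points for many small primes $\ell$. For larger $n$, the sum \eqref{eq:intro} is governed by the $n$th cohomology group of an $n$-dimensional variety, for which we have no description by torsion points in general.

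Whether the theorems of Schoof and Pila hold in higher dimension is a basic problem of algorithmic number theory; see \cite{Wan}, \cite{Serre}, and the epilogue of \cite{EC}. It has two forms. In the first, one fixes a variety over $\Z$ and asks for its number of points modulo $p$ in time polynomial in $\log p$. In the second, which is stronger, one fixes only the number of variables and the degree, and the equations over $\F_q$ are part of the input.

For the first form, Edixhoven, Couveignes, and their collaborators \cite{EC} treated the motives of modular forms of level one. The closest earlier result known to us is that of Saxena and Venkatesh \cite{SV}, who give a randomized polynomial time algorithm for the reductions of a fixed smooth projective surface over a number field. In arbitrary dimension, the $p$-adic algorithm of Lauder and Wan \cite{LW} runs in polynomial time when the characteristic is small. For a fixed scheme over $\Z$, Harvey \cite{Harvey} needs time $p^{1/2+o(1)}$ at a single prime, and polynomial time on average over all primes up to a bound. \'Etale cohomology with finite coefficients is computable \cite{MO,PTvL}, but those algorithms come with no polynomial bound in $\ell$.

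\subsection{Results}
Our main theorem settles both forms of the problem. Throughout, $\F_q$ is given as $\F_p[x]/(\bar h)$ with $\bar h$ monic and irreducible. All algorithms are deterministic, and time is measured in bit operations.

\begin{theorem}\label{thm:main}
Fix a morphism $X\to S$ of schemes of finite type over $\Z$, with $S$ closed in an affine space. There is an algorithm which, given a finite field $\F_q$ and a point $s\in S(\F_q)$, computes $\#X_s(\F_q)$ and the zeta function of $X_s$ in time $(\log q)^{O(1)}$.
\end{theorem}

The fibers need not be smooth or proper. Taking for $S$ the space of coefficients of a system of equations, or taking $S=\operatorname{Spec}\Z$, gives the following.

\begin{cor}\label{cor:count}\
\begin{enumerate}
\item Fix $n$, $m$, and $D$. Given $\F_q$ and $f_1,\dots,f_m\in\F_q[x_1,\dots,x_n]$ of degree at most $D$, one can compute the number of solutions and the zeta function of $f_1=\dots=f_m=0$ in time $(\log q)^{O(1)}$.
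\item For every scheme $X$ of finite type over $\Z$, the function $p\mapsto\#X(\F_p)$ can be computed in time $(\log p)^{O(1)}$.
\end{enumerate}
\end{cor}

The sums \eqref{eq:intro} are special cases of Greene's Gaussian hypergeometric functions, which we recall in Section \ref{ss:greene}.

\begin{cor}\label{cor:greene}
Fix $n\ge1$ and $N\ge1$. Let $q\equiv1\pmod N$, and let a character $\eta$ of $\F_q^\times$ of order $N$ be specified by an element $\xi$ with $\eta(\xi)=e^{2\pi i/N}$. If $A_0,\dots,A_n,B_1,\dots,B_n$ are powers of $\eta$ and $\lambda\in\F_q$, then the exact value of
\[
{}_{n+1}F_n\left(\begin{matrix}A_0,&A_1,&\dots,&A_n\\&B_1,&\dots,&B_n\end{matrix};\lambda\right)_q
\]
can be computed in time $(\log q)^{O(1)}$.
\end{cor}

In our algorithm, branched covers of the line take the place of torsion points. The main step is a polynomial time version of the Riemann existence theorem. Fix distinct nonzero complex numbers $c_1,\dots,c_r$, and loops $\gamma_1,\dots,\gamma_r$ which freely generate
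\[
\Pi=\pi_1(\C\setminus\{c_1,\dots,c_r\},0).
\]
Let $K\subset\C$ be a number field, and let $\Delta\in K[t]$ be monic with roots $b_1,\dots,b_r$, where $|b_j-c_j|<\epsilon$. For small $\epsilon$, the same loops identify $\Pi$ with the fundamental group of the complement of the $b_j$. A homomorphism $\rho:\Pi\to S_d$ then describes a cover of this complement with a numbering of its fiber over $0$. The group $G_K=\Gal(\Qb/K)$ acts on these covers, and we write $\rho\mapsto{}^\sigma\!\rho$ for the action.

\begin{theorem}\label{thm:covers}
If $\epsilon$ is small enough, one can attach to each $(\Delta,\rho)$ a matrix $w(\rho)$ of algebraic numbers with the following properties.
\begin{enumerate}
\item For $\rho,\rho':\Pi\to S_d$, we have $w(\rho)=w(\rho')$ if and only if $\rho=\rho'$.
\item We have $w({}^\sigma\!\rho)=\sigma(w(\rho))$ for all $\sigma\in G_K$.
\item Given $K$, $\Delta$, $\rho$, and an upper bound $\Theta$ for the size of the $G_K$-orbit of $\rho$, one can compute $w(\rho)$ in time polynomial in $d$, $\Theta$, and the size of $(K,\Delta)$.
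\end{enumerate}
\end{theorem}

Several ideas in the proof come from earlier work. Working modulo many small primes is due to Schoof, and fibering a variety repeatedly in curves is due to Artin \cite[Exp.~XI]{SGA4}. Couveignes and Edixhoven \cite{EC} combine numerical approximation with height bounds from Arakelov theory, and they propose to approach surfaces through covers of a base curve. Height bounds aimed at that proposal appear in \cite{EdJS,Javanpeykar}, and Jin \cite{Jin} computes cohomology on curves by means of torsors. Computing covers by matching power series is an established numerical method; see \cite{KMSV}.

Three features make these ideas work in every dimension and uniformly in families. We compute groups of cocycles, so that only covers of the line ever occur. We describe a cover by Taylor coefficients of holomorphic differentials, whose heights are controlled by Bost's lower bound for the Faltings height. Finally, we lift the input to a point which is close to a fixed complex point, so that all topological data are constants of the algorithm.

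\subsection{Outline of this paper}
We collect the tools we need in Section \ref{sec:prelim}. Section \ref{sec:legendre} illustrates the method on Legendre curves. Theorem \ref{thm:covers} is proved in Section \ref{sec:covers}, and Theorem \ref{thm:main} and Corollary \ref{cor:greene} in Section \ref{sec:main}. Section \ref{sec:remarks} discusses the scope of the results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algorithms for number fields}\label{ss:nf}
We regard $\Qb$ as a subfield of $\C$. An algebraic number is given by its minimal polynomial and an approximation which isolates it, and $h(\cdot)$ denotes the absolute logarithmic height. We use the following standard facts.
\begin{itemize}
\item[a)] An algebraic number of degree at most $m$ and height at most $H$ can be recovered from $(m+H)^{O(1)}$ of its binary digits, in time $(m+H)^{O(1)}$ \cite{KLL}.
\item[b)] Polynomials over number fields can be factored in polynomial time. Hence, given a list of algebraic numbers generating a field $L$, one can find a primitive element, express the given numbers in it, and list the automorphisms of $L$, in time polynomial in $[L:\Q]$ and the size of the list \cite[\S3]{Lenstra}.
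\item[c)] Given $L$ and a prime $p$, an order of $L$ which is maximal at $p$ can be found in polynomial time \cite[\S4]{Lenstra}.
\end{itemize}

Frobenius elements can be found without factoring polynomials modulo $p$.

\begin{lemma}\label{lem:frob}
Let $L/K$ be a Galois extension of number fields. Let $\mathfrak p\mid p$ be a prime of $K$ with residue field of order $q$, given by generators in $\cO_K\otimes\Z_{(p)}$. In polynomial time one can find $\sigma\in\Gal(L/K)$ such that, for some prime $\mathfrak P\mid\mathfrak p$, we have $\sigma z\equiv z^q\pmod{\mathfrak P}$ for all $z\in\cO_L$.
\end{lemma}

\begin{proof}
By b) and c), we can compute the $\F_p$-algebra $\cO_L/\mathfrak p\cO_L$ with its Galois action. For each $\sigma$, form the ideal generated by the elements $\sigma z-z^q$, where $z$ runs over a basis. Then $\sigma$ has the stated property exactly when this ideal is proper, and that is decided by linear algebra.
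\end{proof}

\subsection{Faltings heights}\label{ss:faltings}
The absolute values of a number field $L$ are normalized to extend those of $\Q$, and we put $n_v=[L_v:\Q_v]/[L:\Q]$. Let $C/L$ be a disjoint union of smooth, projective, geometrically connected curves of positive genus, with a semistable model $\mathcal C$ over $\cO_L$. Put $H=H^0(C,\Omega^1)$ and $g=\dim H$. At a finite place we norm $H$ by the lattice $H^0(\mathcal C,\omega_{\mathcal C/\cO_L})$. At an infinite place we use $\|\omega\|^2=\frac i2\int\omega\wedge\overline\omega$.

If $a$ is a nonzero linear form on $\bigwedge^gH$, then $\sum_vn_v\log\|a\|_v$ is the sum of the stable Faltings heights of the Jacobians of the components. By a theorem of Bost \cite{Bost}, for which see also the appendix of \cite{GR}, there is an absolute constant $c_0>0$ such that
\begin{equation}\label{eq:bost}
\sum_vn_v\log\|a\|_v\ge-c_0\,g.
\end{equation}

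\subsection{Marked covers and cocycles}\label{ss:cocycles}
Let $U=\{\Delta\ne0\}\subset\A^1_K$ with $\Delta$ as in the introduction. The rational point $0$ gives a decomposition $\pi_1^{\text{\'et}}(U,0)=\widehat\Pi\rtimes G_K$. By the Riemann existence theorem, homomorphisms $\rho:\Pi\to S_d$ correspond to finite \'etale covers of $U_{\Qb}$ with a numbered fiber over $0$. Conjugating the cover and the numbered points by $\sigma\in G_K$ gives
\[
{}^\sigma\!\rho(\gamma)=\rho(\sigma^{-1}\gamma\sigma)\qquad(\gamma\in\widehat\Pi).
\]

Let $M$ be a finite-dimensional $\F_\ell$-representation of $\widehat\Pi\rtimes G_K$, and write $\sigma_M$ for the action of $\sigma\in G_K$. The group $Z(M)=Z^1(\widehat\Pi,M)$ of continuous cocycles is identified with $M^r$ by evaluation at $\gamma_1,\dots,\gamma_r$. It carries the Galois action $(\sigma c)(\gamma)=\sigma_M\,c(\sigma^{-1}\gamma\sigma)$. Each cocycle $c$ defines an action of $\Pi$ on the finite set $M$ by
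\[
\rho_c(\gamma)x=\gamma x+c(\gamma),
\]
and $\rho_c$ determines $c$. From the definitions,
\begin{equation}\label{eq:conj}
{}^\sigma\!\rho_c=\sigma_M^{-1}\,\rho_{\sigma c}\,\sigma_M.
\end{equation}

\subsection{Sheaves on families of punctured lines}\label{ss:sheaves}
Let $T$ be a scheme. We call $\Delta\in\cO(T)[t]$ \emph{admissible} if it is monic of positive degree and if its discriminant and constant term are units. In that case let $U=\{\Delta\ne0\}\subset\A^1_T$, with projection $f:U\to T$ and zero section $e$, and let $j$ be the inclusion of $U\setminus e(T)$ in $U$. For a sheaf $\cF$ on $U$ we put
\[
\sE\cF=e^*\cF,\qquad \sZ\cF=R^1f_*(j_!j^*\cF).
\]
We write $\varphi_x$ for the arithmetic Frobenius at a point $x$ with values in a finite field.

\begin{lemma}\label{lem:sheaves}
Let $T$ be integral and smooth over $\Z[1/\ell]$, and let $\cF$ be a lisse sheaf of finite-dimensional $\F_\ell$-vector spaces on $U$. Then $\sZ\cF$ is lisse and its formation commutes with base change. At a point of $T$ with values in a number field, its stalk is the Galois module $Z(M)$, where $M$ is the stalk of $\sE\cF$. For a finite field $\F_Q$ and $u\in T(\F_Q)$, we have in $\F_\ell$
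\begin{equation}\label{eq:trace}
\sum_{x\in U_u(\F_Q)}\Tr(\varphi_x\mid\cF)=Q\bigl(\Tr(\varphi_u\mid\sE\cF)-\Tr(\varphi_u\mid\sZ\cF)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The complement of $U$ in $\PP^1_T$ is finite \'etale over $T$. The sheaf $\cF$ is tame along it, because $T$ is regular with generic point of characteristic $0$. Hence the sheaves $R^kf_*\cF$ are lisse and commute with base change; see \cite[Exp.~XIII, \S2]{SGA1} and \cite[\S4.7]{Katz}. They vanish for $k\ge2$. The sequence $0\to j_!j^*\cF\to\cF\to e_*\sE\cF\to0$ gives
\begin{equation}\label{eq:four}
0\to f_*\cF\to\sE\cF\to\sZ\cF\to R^1f_*\cF\to0,
\end{equation}
and the first assertion follows. A stalk of $\sZ\cF$ classifies $\cF$-torsors on the geometric fiber together with a point over $0$. These are the torsors described by the actions $\rho_c$, which gives the second assertion.

For the last, apply the trace formula modulo $\ell$ \cite{SGA45} to the dual sheaf $\cF^\vee$. By Poincar\'e duality, the left side of \eqref{eq:trace} equals $Q\sum_k(-1)^k\Tr(\varphi_u\mid R^kf_*\cF)$. Now use \eqref{eq:four}.
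\end{proof}

\subsection{Gaussian hypergeometric functions}\label{ss:greene}
Every character of $\F_q^\times$, including the trivial one, is given the value $0$ at $0$. By \cite[Defn.~3.5, Thms.~3.6 and 3.13]{Greene}, the function in Corollary \ref{cor:greene} vanishes at $\lambda=0$, and for $\lambda\neq0$ it equals
\begin{equation}\label{eq:greene}
\frac{\prod_{i=1}^nA_iB_i(-1)}{q^n}\sum_{x\in\F_q^n}\overline{A_0}(1-\lambda x_1\cdots x_n)\prod_{i=1}^nA_i(x_i)\,\overline{A_i}B_i(1-x_i).
\end{equation}

\section{The case of Legendre curves}\label{sec:legendre}

The method is easiest to see on the curve $y^2=x(x-1)(x-\lambda)$, with $q$ odd and $\lambda\ne0,\pm1$. Put $t=x+1$, so that the curve becomes
\[
y^2=\Delta(t)=(t-1)(t-2)(t-1-\lambda).
\]
Let $\ell$ be an odd prime not dividing $q$, and let $\cF$ be the rank one sheaf defined by $\sqrt\Delta$. If the curve has $q+1-a$ points, then \eqref{eq:trace} reads
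\[
a\equiv q\bigl(\Tr(\varphi_\lambda\mid\sZ\cF)-\chi(\Delta(0))\bigr)\pmod\ell.
\]

We lift $\lambda$ to an element of a number field $K\subset\C$ which is very close to $2$. The branch points are then close to $1,2,3$, whatever the input was. We take standard loops $\gamma_1,\gamma_2,\gamma_3$ around them. Each acts on $M=\F_\ell$ by $-1$, and $G_K$ acts through the character of $\sqrt{\Delta(0)}$. Thus $Z(M)=\F_\ell^3$, and $\rho_c(\gamma_j)$ is the reflection $x\mapsto c(\gamma_j)-x$. Theorem \ref{thm:covers} labels these $\ell^3$ covers by algebraic numbers. Frobenius permutes the labels, and by \eqref{eq:conj} this gives its matrix on $Z(M)$. We obtain $a$ modulo $\ell$.

When $c$ is not a coboundary, $\rho_c$ describes the map on $x$-coordinates induced by an isogeny of degree $\ell$ onto our curve. So this computation contains the same information as Schoof's. However, it never uses the group law, and it can be repeated with $Z(M)$ in place of $M$.

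\section{The proof of Theorem \ref{thm:covers}}\label{sec:covers}

In this section, implied constants and the constants $C_1,C_2,\dots>1$ depend only on the $c_j$ and the $\gamma_j$. A quantity is \emph{polynomially bounded} if it is at most a fixed polynomial in $d$, $\Theta$, and the size of $(K,\Delta)$.

\subsection{The invariant}
We wish to recognize a cover by its holomorphic differentials. Since it may have genus $0$, as in Section \ref{sec:legendre}, we first enlarge it. Fix an integer $R$ such that the $c_j$ and the $\gamma_j$ lie in $|t|<R-1$. Let $Y\to\PP^1$ be the smooth projective cover attached to $\rho$, which may be disconnected. Let $C\to Y$ be the double cover defined by
\[
z^2=R^4-t^4.
\]
It is ramified over every component of $Y$, so the components of $C$ and $Y$ correspond. The map $t:C\to\PP^1$ has degree $2d$ and is unramified outside
\[
B=\{b_1,\dots,b_r,\pm R,\pm iR,\infty\}.
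\]
Every component of $C$ covers an elliptic curve, and so has positive genus. By Riemann--Hurwitz, on a connected cover of degree $m$ unramified outside $B$, a nonzero holomorphic differential has at most $(r+3)m$ zeros. In particular, $H=H^0(C,\Omega^1)$ has dimension $g\le(r+4)d$.

For $1\le x\le d$, let $P_x\in C$ be the point with $z=R^2$ above the $x$th point of the fiber of $Y$ over $0$. Expand $\omega\in H$ at $P_x$ as
\[
\omega=\sum_{k\ge0}a_{x,k}(\omega)\,t^k\,dt.
\]
Put $\nu=4(r+3)d^2+1$, and let $a:H\to\Qb^{\,d\nu}$ be the map with coordinates $a_{x,k}$ for $k<\nu$, in lexicographic order. It is injective, since every component contains some $P_x$. Let $W(\rho)$ be its image. Let $I_0$ be the set of $g$ indices obtained by keeping each coordinate which is linearly independent of the earlier ones on $H$. We define $w(\rho)$ to be the unique $d\nu\times g$ matrix whose columns span $W(\rho)$ and whose rows in $I_0$ form the identity matrix.

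\begin{lemma}\label{lem:inv}
Parts (1) and (2) of Theorem \ref{thm:covers} hold.
\end{lemma}

\begin{proof}
Part (2) holds because the curve $z^2=R^4-t^4$ and its point $(0,R^2)$ are defined over $\Q$.

For (1), we first find $\omega\in H$ for which the $d$ numbers $a_{x,0}(\omega)$ are distinct. If $\omega_0\in H^0(Y,\Omega^1(2t^*\infty))$, then $\omega_0/z$ is holomorphic on $C$. The divisor $2t^*\infty-t^*0$ has positive degree on each component of $Y$, so $H^1(Y,\Omega^1(2t^*\infty-t^*0))=0$. Hence the values of $\omega_0/dt$ on the fiber over $0$ can be prescribed freely.

Now suppose $W(\rho)=W(\rho')$, and choose a differential $\omega'$ on the curve $C'$ attached to $\rho'$ with the same image as $\omega$. The component of the normalization of $C\times_{\PP^1}C'$ through $(P_x,P'_x)$ has degree at most $4d^2$ over $\PP^1$. On it, $\omega-\omega'$ is holomorphic and vanishes to order at least $\nu$ at that point, so it is zero. Thus $\omega$ and $\omega'$ have the same germ $\omega_x$ at their $x$th points. The loop $\gamma_j$ lies in a disc on which $z$ is single valued. Continuing $\omega_x$ along it therefore gives both $\omega_{\rho(\gamma_j)x}$ and $\omega_{\rho'(\gamma_j)x}$. The germs are distinct, so $\rho=\rho'$.
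\end{proof}

By (2), the entries of $w(\rho)$ lie in the fixed field $K_\rho$ of the stabilizer of $\rho$, and $[K_\rho:K]\le\Theta$.

\subsection{Heights}
Choose a number field $L\supset K_\rho$ over which the components of $C$, the map $t$, the points $P_x$, and the points of $B$ are defined, and over which $C$ is semistable. This field is used only in the estimates. We norm $H$ as in Section \ref{ss:faltings}. For a place $v$ of $L$, let $\beta_v$ be the minimum of $1$ and the numbers $|b|_v$ with $b\in B\setminus\{\infty\}$, and put
\[
\kappa_v=\begin{cases}\nu\,\beta_v^{-\nu}&\text{if $v$ is infinite},\\[2pt]
|\nu!|_v^{-1}\,\bigl(|(2d)!|_v\,\beta_v\bigr)^{-\nu}&\text{if $v$ is finite}.\end{cases}
\]
Then $\kappa_v\ge1$, and
\[
\Lambda:=\sum_vn_v\log\kappa_v\le\log\nu+\log\nu!+\nu\log(2d)!+\nu\sum_{b\in B\setminus\{\infty\}}h(b)
\]
is polynomially bounded.

\begin{lemma}\label{lem:cauchy}
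For every place $v$ and all $k<\nu$, we have $\|a_{x,k}\|_v\le\kappa_v$.
\end{lemma}

\begin{proof}
If $v$ is infinite, the disc $|t|<\beta_v$ lifts isomorphically to a neighborhood of $P_x$. Integrating over it gives $\|\omega\|_v^2\ge\pi|a_{x,k}(\omega)|_v^2\,\beta_v^{2k+2}/(k+1)$, as required.

Let $v$ be finite, and work on the component of $C$ through $P_x$. Let $F/L_v$ be a finite extension with uniformizer $\varpi$, and take $\mu\in F$ with $0<|\mu|<\beta_v$. Put $\tau=t/\mu$ and $\partial=d/d\tau$. Let $A_0$ be the valuation ring of the completion of $F(\tau)$ for the Gauss norm. It is a discrete valuation ring with uniformizer $\varpi$, and $\partial A_0\subset A_0$. Let $|\cdot|_u$ be an extension of the Gauss norm to $F(C)$, and let $A_1$ be the valuation ring of the completion. It is free over $A_0$, of some rank $m\le2d$.

The element $1/(m\varpi)$ has trace $1/\varpi$, so it is not in the inverse different. Hence the different of $A_1/A_0$ contains $m\varpi$. (This observation is due to Lenstra; see \cite[\S4.1]{Javanpeykar}.) Both rings are regular, so $A_1$ is a complete intersection over $A_0$, and the Jacobian determinant of a presentation generates the different \cite[\S10]{Kunz}. Applying $\partial$ to the equations of the presentation and using Cramer's rule gives $m\varpi\,\partial A_1\subset A_1$. The same inclusion then holds for finite unramified extensions of $A_1$. Scaling by powers of $\varpi$, we get on their fraction fields
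\begin{equation}\label{eq:der}
|\partial y|_u\le\theta\,|y|_u,\qquad\text{where }\theta=|(2d)!\,\varpi^2|^{-1}.
\end{equation}

Let $\omega\in H^0(\mathcal C,\omega_{\mathcal C/\cO_L})$. The valuation $u$ has a center on the proper semistable curve $\mathcal C_{\cO_F}$. On an \'etale neighborhood of that center, $\omega$ has the form $y_1\,dy_2$ or $y_1\,dy_2/y_2$ with $y_1,y_2$ regular. The $A_1$-point of $\mathcal C$ lifts to this neighborhood after a finite unramified extension. So \eqref{eq:der} gives $|\omega/d\tau|_u\le\theta$. It follows that the function $y=\partial^k(\omega/d\tau)$ satisfies $|y|_u\le\theta^{k+1}$ for every $u$.

The map $t$ is unramified over the closed disc $|\tau|\le1$, so $y$ has no pole above that disc. The coefficients of its characteristic polynomial over $F(\tau)$ therefore have no poles in the disc, and their values at $0$ are bounded by their Gauss norms. Consequently $|y(P_x)|\le\theta^{k+1}$. Finally, $y(P_x)=k!\,\mu^{k+1}a_{x,k}(\omega)$. Enlarging $F$ so that $|\varpi|\to1$ and $|\mu|\to\beta_v$ proves the lemma.
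\end{proof}

For a set $I$ of indices, let $a_I$ be the exterior product of the corresponding coordinates of $a$. A norm without a subscript refers to the given embedding in $\C$.

\begin{prop}\label{prop:height}
The entries of $w(\rho)$ have polynomially bounded height. Moreover, $-\log\|a_I\|$ is polynomially bounded whenever $a_I\ne0$.
\end{prop}

\begin{proof}
Suppose first that $\#I=g$ and $a_I\ne0$. By Lemma \ref{lem:cauchy} and Hadamard's inequality, $\|a_I\|_v\le\kappa_v^g$. Together with \eqref{eq:bost}, this gives
\begin{equation}\label{eq:sum}
\sum_vn_v\log\frac{\kappa_v^g}{\|a_I\|_v}\le g(\Lambda+c_0),
\end{equation}
where every term is nonnegative. By Cramer's rule, a nonzero entry of $w(\rho)$ has the form $\pm a_{I'}/a_{I_0}$ with $\#I'=g$. Its absolute value at $v$ is at most $\kappa_v^g/\|a_{I_0}\|_v$, so its height is at most $g(\Lambda+c_0)$.

The embeddings $L\to\C$ which restrict to the inclusion of $K_\rho$ give isomorphic marked curves, and hence the same value $\|a_I\|$. Their total weight in \eqref{eq:sum} is $1/[K_\rho:\Q]$. Therefore
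\[
-\log\|a_I\|\le\Theta\,[K:\Q]\,g(\Lambda+c_0).
\]
If $\#I<g$ and $a_I\ne0$, extend $I$ to a set $I'$ of size $g$ with $a_{I'}\ne0$, and use $\|a_{I'}\|\le\kappa_v^g\|a_I\|$ at the given embedding.
\end{proof}

\subsection{Numerical approximation}
We now work over $\C$. We describe a differential by power series on discs which cover $C$, and measure how far these series are from agreeing.

Call the points $0,c_1,\dots,c_r,\pm R,\pm iR,\infty$ \emph{special}. Fix finitely many open discs $V_\alpha\subset\PP^1(\C)$ such that the concentric discs $\frac12V_\alpha$ of half the radius cover $\PP^1(\C)$; at $\infty$ we use the coordinate $1/t$. We require that each special point is the center of one disc and lies in the closure of no other. All radii and all other centers are taken in $\Q(i)$. Fix a smooth partition of unity $(\phi_\alpha)$, with $\phi_\alpha$ compactly supported in $\frac12V_\alpha$. Near a special point, one of the $\phi_\alpha$ equals $1$.

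For each pair $\alpha\ne\beta$, cover $\operatorname{supp}\phi_\alpha\cap\operatorname{supp}\phi_\beta$ by finitely many \emph{test discs} $D\subset\C$, with centers and radii in $\Q(i)$, such that the closure of $2D$ lies in $\frac12V_\alpha\cap\frac12V_\beta$. Also fix a connected finite union $\Omega$ of open discs in $\C$, whose closure contains no special point, which contains the supports of all $d\phi_\alpha$ and carries the fundamental group of the complement of the special points. Now move the disc centered at $c_j$ so that its center is $b_j$. We choose $\epsilon$ so small that all the above properties persist with $b_j$ in place of $c_j$.

Let $\mathcal X$ be the Hilbert space of tuples $\xi=(\xi_\alpha)$, where $\xi_\alpha$ is a square integrable holomorphic differential on $t^{-1}(V_\alpha)\subset C$. Define $\mathcal Y$ in the same way using the test discs. Let $\cA:\mathcal X\to\mathcal Y$ record the difference $\xi_\alpha-\xi_\beta$ above each test disc of the pair $\alpha,\beta$. Let $J:\mathcal X\to\C^{d\nu}$ record the first $\nu$ Taylor coefficients at each $P_x$, using the disc centered at $0$. Restriction gives a map $\iota:H\to\mathcal X$ with $\cA\iota=0$ and $J\iota=a$. We have
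\[
\|\cA\|\le C_1,\qquad\|\iota\|\le C_1,\qquad\|J\|\le C_1^\nu.
\]

\begin{lemma}\label{lem:glue}
There is a linear map $G:\mathcal X\to H$ with $\|G\|\le1$ and $G\iota=1$, such that
\[
\|J\xi-aG\xi\|\le C_2^\nu\,\|\cA\xi\|\qquad(\xi\in\mathcal X).
\]
\end{lemma}

\begin{proof}
Put $\psi=\sum_\alpha\phi_\alpha\xi_\alpha$, a smooth $(1,0)$-form on $C$, and let $G\xi$ be its orthogonal projection to $H$. Then $G\iota=1$, and $\|G\xi\|\le\|\psi\|\le\|\xi\|$ by convexity. At a point where $\phi_\beta>0$, we have $d\psi=\sum_\alpha d\phi_\alpha\wedge(\xi_\alpha-\xi_\beta)$. So $d\psi$ is supported in $t^{-1}(\Omega)$, and its $L^2$ norm for the Euclidean metric there is $O(\|\cA\xi\|)$.

By the Hodge decomposition, $\psi-G\xi=\partial u$ for a smooth function $u$, where $\partial u$ now denotes the $(1,0)$-part of $du$. Since $C$ is compact, $\|du\|=O(\|\partial u\|)$. The set $t^{-1}(\Omega)$ is a union of $O(d)$ copies of fixed discs, with fixed overlaps, and it meets each component of $C$ in a connected set. By the Poincar\'e inequality on a disc, the means of $u$ on two overlapping copies differ by $O(\|du\|)$. Hence, after subtracting a constant from $u$ on each component of $C$, all these means are $O(d\,\|du\|)$, and
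\[
\|u\|_{L^2(t^{-1}\Omega)}=O(d^{3/2}\|\partial u\|).
\]
Stokes' theorem now gives
\[
\|\partial u\|^2=\frac12\Bigl|\int_C\psi\wedge d\overline u\,\Bigr|=\frac12\Bigl|\int_C\overline u\,d\psi\Bigr|=O\bigl(d^{3/2}\|\partial u\|\,\|\cA\xi\|\bigr).
\]
Thus $\|\psi-G\xi\|=O(d^{3/2}\|\cA\xi\|)$. Above a fixed disc about $0$, the form $\psi$ equals the component of $\xi$ used to define $J$. Cauchy's estimates on that disc finish the proof.
\end{proof}

For $0<\delta<1$, define
\[
Q_\delta=(1+\delta^{-2}\cA^*\cA)^{-1},\qquad\Gamma=JQ_\delta J^*,\qquad\Gamma'=aGQ_\delta G^*a^*.
\]
The matrix $\Gamma$ is the one we can compute, while $\Gamma'$ determines $w(\rho)$ exactly.

\begin{lemma}\label{lem:gram}
We have $\|\Gamma-\Gamma'\|\le C_3^\nu\delta$ and $C_1^{-2}aa^*\le\Gamma'\le aa^*$. For $\delta=2^{-P}$, the matrix $\Gamma$ can be computed with error at most $\delta$ in time polynomial in $d$, $P$, and the size of $(K,\Delta)$.
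\end{lemma}

\begin{proof}
We have $\|Q_\delta^{1/2}\|\le1$ and $\|\cA Q_\delta^{1/2}\|\le\delta$. Lemma \ref{lem:glue} gives $\|(J-aG)Q_\delta^{1/2}\|\le C_2^\nu\delta$, and the first claim follows. The operator $Q_\delta$ is positive, and is the identity on $\ker\cA$, which contains $\iota H$. So $C_1^{-2}\iota\iota^*\le Q_\delta\le1$. Since $G\iota=1$ and $\|G\|\le1$, we get $C_1^{-2}\le GQ_\delta G^*\le1$, which gives the second claim.

For the third, we use explicit bases. A component of $t^{-1}(V_\alpha)$ of degree $m\le2d$ over $V_\alpha$ is a unit disc, with coordinate $\zeta$ equal to an $m$th root of the normalized coordinate of $V_\alpha$. The forms $\sqrt{(k+1)/\pi}\,\zeta^kd\zeta$, for $k\ge0$ and all components, are an orthonormal basis of $\mathcal X$. We use the analogous basis of $\mathcal Y$, with exponent $l$. The components, and the branch of $\zeta$ on each sheet above a test disc, are read off by evaluating $\rho$ on finitely many fixed words, together with the fixed monodromy of $z$. The entries of $\cA$ are then normalized coefficients of binomial series. Each can be computed to any precision in time polynomial in $d,k,l$, the number of digits, and the size of the input.

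The $k$th basis form has norm $2^{-(k+1)/m}$ above $\frac12V_\alpha$. Since $2D\subset\frac12V_\alpha$, an entry of $\cA$ with exponents $k,l$ is at most $2^{-k/(2d)-l}$ in absolute value. Discarding the entries with $\max(k,l)\ge P'$ thus changes $\cA$ by $O(d^2\,2^{-P'/(2d)})$ in operator norm. By the resolvent identity, a change of size $\epsilon'\le1$ in $\cA$ changes $Q_\delta$ by $O(\delta^{-2}\epsilon')$. Finally, $J$ has explicit entries and involves only exponents $k<\nu$. It therefore suffices to take $P'=O(d(P+\nu))$, to round the entries to $O(P+\nu)$ digits, and to invert one matrix of size $O(dP')$ over $\Q(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
By Lemma \ref{lem:inv}, only (3) remains. The principal minor of $aa^*$ on a set $I$ is $\|a_I\|^2$. By Lemma \ref{lem:gram}, the same minor of $\Gamma'$ is $0$ if $a_I=0$, and is at least $C_1^{-2g}\|a_I\|^2$ otherwise. By Proposition \ref{prop:height}, there is a polynomially bounded $P_0$ such that every nonzero principal minor of $\Gamma'$ exceeds $2^{-P_0}$, and every entry has absolute value at most $2^{P_0}$.

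Hence, for a polynomially bounded $P$, our approximation to $\Gamma$ decides whether any given principal minor of $\Gamma'$ vanishes. We find $I_0$ with $d\nu$ such tests. The column space of $\Gamma'$ is that of $aa^*$, namely $W(\rho)\otimes\C$. Therefore
\[
w(\rho)=\Gamma'_{\bullet,I_0}\,(\Gamma'_{I_0,I_0})^{-1},
\]
where the subscripts select rows and columns. Replacing $\Gamma'$ by our approximation in this formula loses a polynomially bounded number of digits. The entries of $w(\rho)$ have degree at most $\Theta[K:\Q]$ and polynomially bounded height. For a large enough polynomially bounded $P$, we recover them exactly by a) of Section \ref{ss:nf}.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:greene}}\label{sec:main}

We say that a family $X\to S$ is \emph{tractable} if, for each fixed $j\ge1$, the number $\#X_s(\F_{q^j})$ can be computed from $s\in S(\F_q)$ in time $(\log q)^{O(1)}$. Implied constants in this section depend on the family and on $j$. Any finite amount of data depending only on these may be built into the algorithm.

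\subsection{Towers of punctured lines}
We first treat families of a special shape. Suppose that
\begin{equation}\label{eq:base}
S=\operatorname{Spec}\ \Z[u_1,\dots,u_k,1/f_0][v]/(f_1)
\end{equation}
is integral, where $0\ne f_0\in\Z[u_1,\dots,u_k]$ and $f_1$ is monic in $v$ with unit discriminant. Put $U_0=S$, and for $1\le i\le n$ let
\[
U_i=\{\Delta_i\ne0\}\subset\A^1_{U_{i-1}},
\]
where $\Delta_i\in\cO(U_{i-1})[t_i]$ is admissible. Finally, let $X\subset\A^1_{U_n}$ be defined by a monic polynomial $f_2\in\cO(U_n)[y]$ with unit discriminant. We call such a family $X\to S$ a \emph{tower}.

\begin{prop}\label{prop:tower}
Every tower is tractable.
\end{prop}

\begin{proof}
Let $p$ be the characteristic of $\F_q$, and let $\ell\ne p$ be prime. Let $\cF$ be the direct image of $\F_\ell$ under the finite \'etale map $X[1/\ell]\to U_n[1/\ell]$. A word $\mathsf W$ of length $n-i$ in the letters $\sE,\sZ$ defines a lisse sheaf $\mathsf W\cF$ on $U_i[1/\ell]$, whose rank is independent of $\ell$. Applying \eqref{eq:trace} $n$ times with $Q=q^j$ gives
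\begin{equation}\label{eq:count}
\#X_s(\F_{q^j})\equiv q^{jn}\sum_{\mathsf W\in\{\sE,\sZ\}^n}(-1)^{|\mathsf W|}\,\Tr(\varphi_s^j\mid\mathsf W\cF)\pmod\ell,
\end{equation}
where $|\mathsf W|$ is the number of letters $\sZ$. The left side is $O(q^{jn})$, so it is determined by its residues modulo the primes $\ell\ne p$ up to a bound $O(\log q)$. It suffices to evaluate the right side in time polynomial in $\ell$ and $\log q$.

\smallskip
\emph{Step 1: the fixed topological data.}
Fix $u^0\in\Z^k$ with $f_0(u^0)\ne0$, and let $s_0$ be one of the finitely many points of $S(\C)$ above it. For a point $s'$ of $S$, write $s'_{(i)}=(s',0,\dots,0)\in U_i$. For each $i$, fix free generators of the fundamental group $\Pi_i$, based at $0$, of the fiber of $U_i(\C)$ over $s_{0,(i-1)}$.

The operations $\sE$ and $\sZ$ also make sense for local systems of $\Z$-modules on the spaces $U_i(\C)$. Starting from the direct image of $\Z$, they produce local systems of free $\Z$-modules, because the cocycles of a free group of rank $r$ with values in $M$ form the module $M^r$. For the same reason they commute with reduction modulo $\ell$. By the comparison theorem \cite[Exp.~XVI, \S4]{SGA4}, the reductions are the analytifications of the sheaves $\mathsf W\cF$.

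Numbering the roots of $f_2(s_{0,(n)},y)$ gives a basis of the stalk of $\cF$. Evaluating cocycles on the chosen generators then gives a basis of the stalk of every $\mathsf W\cF$ at $s_{0,(i)}$. In these bases the generators of $\Pi_i$ act by the reductions of integer matrices which do not depend on $\ell$.

Choose a small ball $V\subset S(\C)$ about $s_0$. We require that, for $s'\in V$, the roots of each $\Delta_i(s'_{(i-1)},t)$ stay within the distance $\epsilon$ of Theorem \ref{thm:covers} from their positions at $s_0$. We also require that the roots of $f_2(s'_{(n)},y)$ stay in fixed small discs with disjoint closures. The chosen loops and the numbering then make sense throughout $V$. The resulting bases are locally constant, so the monodromy matrices are the same at all $s'\in V$. We take these balls to be disjoint for the different $s_0$, and separated by their $v$-coordinates. Finally, fix a rational $\epsilon_0>0$ such that every point of $S(\C)$ with $|u-u^0|<\epsilon_0$ lies in one of them.

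\smallskip
\emph{Step 2: lifting the input.}
Write $s=(\bar u,\bar v)$. Lift the polynomial defining $\F_q$ to a monic integer polynomial with coefficients in $[0,p)$, and let $\alpha\in\C$ be a root. The ring $\Z_{(p)}[\alpha]$ is a discrete valuation ring with residue field $\F_q$. Lift $\bar u$ and $\bar v$ to $u'\in\Z[\alpha]^k$ and $v'\in\Z[\alpha]$, again with coefficients in $[0,p)$, and put
\[
\tilde u=u^0+\frac{u'-u^0}{1+p^m}.
\]
We choose $m\ge1$, with $m\log p=O(\log q)$, so that $|\tilde u-u^0|<\epsilon_0$. Then $\tilde u$ still reduces to $\bar u$.

Factor $f_1(\tilde u,v)$ over $\Q(\alpha)$. Its monic factors have coefficients in $\Z_{(p)}[\alpha]$, and exactly one irreducible factor has $\bar v$ as a root modulo $p$. Let $\tilde v\in\C$ be a root of that factor, and put $K=\Q(\alpha,\tilde v)$ and $\tilde s=(\tilde u,\tilde v)$. The ring $\Z_{(p)}[\alpha,\tilde v]$ is finite \'etale over $\Z_{(p)}$, so it equals $\cO_K\otimes\Z_{(p)}$. Its prime $\mathfrak p=(p,\tilde v-v')$ has residue field $\F_q$, and $\tilde s$ reduces to $s$ modulo $\mathfrak p$. All these data have size $(\log q)^{O(1)}$. The point $\tilde s$ lies in one of the balls $V$, which we identify by approximating $\tilde v$.

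For a word $\mathsf W$ of length $n$, the sheaf $\mathsf W\cF$ is lisse on $S[1/\ell]$. So its stalk at $\tilde s$ is a $G_K$-module unramified at $\mathfrak p$, on which a Frobenius element at $\mathfrak p$ acts as $\varphi_s$, up to conjugacy.

\smallskip
\emph{Step 3: the Galois action.}
We claim that for every word $\mathsf W$ of length $n-i$, we can compute in polynomial time a Galois extension $L/K$ of degree $\ell^{O(1)}$ through which $G_K$ acts on the stalk of $\mathsf W\cF$ at $\tilde s_{(i)}$. We can also compute the matrix of each element of $\Gal(L/K)$ in the basis of Step 1.

For the empty word, take the splitting field of $f_2(\tilde s_{(n)},y)$, and number the roots by approximating them. Suppose the claim holds for a sheaf $\cG=\mathsf W\cF$ on $U_i$, with $i\ge1$, stalk $M$, and field $L$. It then holds for $\sE\cG$, which has the same stalk. By Lemma \ref{lem:sheaves}, the stalk of $\sZ\cG$ is $Z(M)$, formed with respect to
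\[
\Delta=\Delta_i(\tilde s_{(i-1)},t)\in K[t].
\]
Step 1 supplies the action of $\Pi_i$ on $M$. After numbering the elements of $M$, we can therefore list the set
\[
\mathcal R=\{b^{-1}\rho_c\,b:\ c\in Z(M),\ b\in\GL(M)\}
\]
of homomorphisms $\Pi_i\to S_d$, where $d=\#M$. Both $d$ and $\#\mathcal R$ are $\ell^{O(1)}$, and $\mathcal R$ is stable under $G_K$ by \eqref{eq:conj}. So Theorem \ref{thm:covers}, with $\Theta=\#\mathcal R$, computes $w(\rho)$ for all $\rho\in\mathcal R$ in polynomial time.

Let $L'$ be generated over $L$ by the entries of these matrices. It is Galois over $K$. By \eqref{eq:conj}, an element of $G_L$ which acts trivially on $Z(M)$ fixes every $\rho\in\mathcal R$, and hence fixes $L'$. Thus
\[
[L':L]\le\#\GL(Z(M))=\ell^{O(1)},
\]
and we can compute $L'$ and $\Gal(L'/K)$ by b) of Section \ref{ss:nf}. For $\sigma\in G_K$ and $c\in Z(M)$, formula \eqref{eq:conj} and Theorem \ref{thm:covers} show that $\sigma c$ is the unique $c'\in Z(M)$ with
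\[
w(\sigma_M^{-1}\rho_{c'}\,\sigma_M)=\sigma(w(\rho_c)).
\]
This condition depends only on the restriction of $\sigma$ to $L'$, and we find $c'$ by trying all candidates. The claim follows by induction, since the number of words is bounded.

\smallskip
\emph{Step 4: the traces.}
For each word of length $n$, apply Lemma \ref{lem:frob} to the field from Step 3 and the prime $\mathfrak p$. Inertia above $\mathfrak p$ acts trivially on the stalk. So the $j$th power of the resulting matrix has trace $\Tr(\varphi_s^j\mid\mathsf W\cF)$. This evaluates \eqref{eq:count}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
To pass to general families we use the following form of Artin's construction.

\begin{lemma}\label{lem:generic}
Let $X\to S$ be a dominant morphism of integral affine schemes of finite type over $\Z$, whose function fields have characteristic $0$. There are dense open subschemes $X'\subset X$ and $S'\subset S$ such that $X'\to S'$ is a tower.
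\end{lemma}

\begin{proof}
Choose a transcendence basis $t_1,\dots,t_n$ of the function field of $X$ over that of $S$, and a primitive element $y$ for the remaining finite extension. Let $f_2$ be its minimal polynomial. For a suitable nonzero $F_n\in\cO(S)[t_1,\dots,t_n]$, the polynomial $f_2$ is defined and has unit discriminant over $\{F_n\ne0\}$, and it cuts out a dense open subscheme of $X$. We may assume that $F_n$ has positive degree in $t_n$.

Let $\Delta_n$ be the monic squarefree part of $F_n$, as a polynomial in $t_n$ over the fraction field of $\cO(S)[t_1,\dots,t_{n-1}]$. Translate $t_n$ by an integer so that $\Delta_n(0)\ne0$. There is a nonzero $F_{n-1}\in\cO(S)[t_1,\dots,t_{n-1}]$ such that, after inverting it, $\Delta_n$ is admissible and $F_n$ divides a power of $\Delta_n$. Repeat this with $F_{n-1}$, and continue until we reach $F_0\in\cO(S)$. By the primitive element theorem, $\{F_0\ne0\}$ contains a dense open subscheme $S'$ of the form \eqref{eq:base}. The polynomials $\Delta_1,\dots,\Delta_n,f_2$ define the required tower over $S'$.
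\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that every family is tractable. Whether $s$ lies in a fixed locally closed subscheme of $S$ is decided by evaluating fixed polynomials. By Noetherian induction, we may therefore assume that $S$ is integral, and it suffices to prove tractability over some dense affine open subscheme. Point counts are additive and do not see nilpotents. So we may also cut $X$ into finitely many locally closed pieces, and assume that it is integral and affine.

Suppose first that the function field of $S$ has characteristic $p>0$. Then $p$ is fixed. The algorithm of Lauder and Wan \cite{LW} computes the zeta function of an affine hypersurface over $\F_{p^m}$, of bounded degree and dimension, in time polynomial in $p$ and $m$. Inclusion and exclusion, applied to the products of the equations of $X_s$, gives tractability.

In characteristic $0$, we use induction on the dimension of the generic fiber. If that fiber is empty, then $X$ is empty over a dense open subscheme of $S$. Otherwise, Lemma \ref{lem:generic} gives a tower $X'\to S'$, which is tractable by Proposition \ref{prop:tower}. The complement of $X'$ in $X_{S'}$ has a generic fiber of smaller dimension, so it is tractable after shrinking $S'$. This completes the induction.

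By Bombieri \cite{Bombieri}, the numerator and denominator of the zeta function of $X_s$ have degree at most a constant $m_0$ which depends only on the family. The numbers $\#X_s(\F_{q^j})$ for $j\le2m_0$ give the first $2m_0+1$ Taylor coefficients of this rational function. We recover it from them by linear algebra.
\end{proof}

\subsection{Proof of Corollary \ref{cor:greene}}
We may assume $\lambda\ne0$. Write each character in \eqref{eq:greene} as $\eta^m$ with $1\le m\le N$. The sum there becomes $\sum_x\eta(f(x))$, for an explicit polynomial $f\in\F_q[x_1,\dots,x_n]$ of degree at most $3nN$. A nonzero value $f(x)$ lies in $\xi^k(\F_q^\times)^N$ exactly when $\eta(f(x))=e^{2\pi ik/N}$. Hence
\[
\sum_{x\in\F_q^n}\eta(f(x))=\frac1N\sum_{k=0}^{N-1}e^{2\pi ik/N}\,\#\{(x,y)\in\F_q^{n+1}:\ y^Nf(x)=\xi^k\}.
\]
Each of these $N$ counts is computed by Corollary \ref{cor:count}. \qed

\section{Remarks}\label{sec:remarks}

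\subsection{Individual cohomology groups}
If $X_s$ is smooth and proper, Deligne's theorem \cite{Deligne} separates the factors of its zeta function by the absolute values of their roots. Factoring over $\Q$ therefore gives the characteristic polynomial of Frobenius on each $H^i(X_{\bar s},\Q_\ell)$ in time $(\log q)^{O(1)}$. This applies, for instance, to all smooth quartic surfaces and all smooth quintic threefolds over finite fields.

\subsection{Limits of the method}
As in Pila's theorem, the exponent of $\log q$ depends on the family. Ours is very large, and the algorithm is not intended for practical use. We do not obtain a bound which is polynomial in the degree $D$ and in $\log q$ simultaneously, even for plane curves. Nor does the method apply to sums with additive characters, such as Kloosterman sums, because the associated covers have degree $p$.

\end{document}
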